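\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\dist}{\operatorname{dist}}

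\title{Metastability and Kramers' law for slow-fast systems of rough differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the behaviour on exponentially long time intervals of a slow-fast system whose slow component is driven by a small fractional Brownian rough path with Hurst parameter $1/4<H<1$. The fast component is a diffusion which depends on the slow one. We identify the metastable states on every exponential time scale. We also prove Kramers' law: despite the long memory of the noise, the transition times between wells are asymptotically exponential, and on the first metastable time scale the slow component becomes a Markov jump process. The exponents are given by an action of the averaged equation on the whole time axis. To our knowledge these results are new for $H\ne1/2$ even without a fast component. The proofs rest on Gaussian isoperimetry, a concentration-compactness argument and a coupling which is uniform in the separation of scales.
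\end{abstract}

\section{Introduction}

The subject of this paper is the long-time behaviour of slow-fast systems with a small noise. In the Markovian case one takes independent Brownian motions (BMs) $b$ and $w$ and considers
\[
\left\{
\begin{array}{lll}
dX_t&=&f(X_t,Y_t)\,dt+\sqrt\eta\,\sigma(X_t)\,db_t,\\
dY_t&=&\ve^{-1}g(X_t,Y_t)\,dt+\ve^{-1/2}h(X_t,Y_t)\,dw_t,
\end{array}
\right.
\]
with $\ve\ll\eta\ll1$. By the averaging principle \cite{khas,fw}, $X$ is close on bounded time intervals to the solution of an equation with an averaged drift $\bar f$. Suppose that $\bar f$ has several stable equilibria, which we call wells. The important events are then the transitions between wells, and they take times of order $e^{V/\eta}$. The Freidlin--Wentzell theory computes the exponents $V$ and the well which is occupied on each exponential time scale \cite{fw,fre}. The transition times are asymptotically exponential \cite{day,gov}. For transitions in fully coupled averaging, see \cite{kif}. A basic tool of this theory is the strong Markov property, which allows one to restart the process after every failed attempt to leave a well.

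Much recent work replaces $b$ by a fractional Brownian motion (fBM). For $H>1/2$ the averaging principle was proved by Hairer and Li \cite{hl}. For $1/3<H\le1/2$ the system consists of rough differential equations (RDEs). It was treated by Pei, Inahama and Xu \cite{pix} and, for general rough drivers, by Inahama \cite{ina}, whose paper is our starting point; see also \cite{llpx}. Large deviation principles are known for RDEs driven by fBM \cite{mss} and for slow-fast systems \cite{gg,yx,xu}. All these theorems concern a bounded time interval. Exit times are named in \cite{xu} as a motivation for uniform large deviations. Without the Markov property, however, finite-time estimates cannot simply be iterated. In fact the classical recipe, which is to minimize the finite-time rate function over the horizon, leads to the wrong variational problem (Remark \ref{rem.action}).

Less is known about long times. Linear equations fall under the extreme value theory of Gaussian processes \cite{llr}. Concentration estimates near stable slow manifolds were obtained in \cite{ekn}. In the physics literature, exponentially distributed escape times were observed numerically in \cite{sgcsm}, and an action on an infinite time axis was used in \cite{ms} to predict the tails of stationary distributions. We know of no earlier proof of Kramers' law, or of the hierarchy of metastable states, for a nonlinear equation driven by fBM with $H\neq1/2$.

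The present paper proves both, for all $H\in(1/4,1)$, with multiplicative noise and with a fast component which receives feedback from the slow one. Three arguments replace the Markov property.

First, we restart the process only at times when the memory of the noise is small. After such a time, Borell's inequality shows that over a very long interval the solution follows a controlled equation up to small local errors. The use of isoperimetry for large deviation bounds goes back to \cite{bl}, and the separation of memory from fresh noise to \cite{hai}.

Second, a concentration-compactness argument in the spirit of \cite{lio} breaks such an approximate solution into finitely many connections between equilibria. This identifies the exponents.

Third, the exponential law requires relative errors $o(1)$ for exponentially small probabilities. We obtain them by splitting off a sparse family of independent Gaussian variables from fBM, a device familiar from the study of correlated Gaussian fields. Conditionally on the rest of the noise the system is Markov, and we couple two copies of it uniformly in $\ve$. This step uses generalized couplings as in \cite{bks} and a singular feedback as in \cite{wang}.

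Section 2 contains the assumptions and the main theorems. In Section 3 we review fractional Brownian rough paths and estimate their memory. Section 4 treats the slow-fast system, first through a deterministic control problem and then probabilistically. The main theorems are proved in Section 5. The averaging estimate that we need is in the appendix.

We use the following notation.
\begin{itemize}
\item Functions on the torus $\T^m=\R^m/\mathbb Z^m$ are identified with periodic functions, and paths are lifted to $\R^m$ when convenient. For a surjective matrix $\sigma$ we write $\sigma^+=\sigma^\top(\sigma\sigma^\top)^{-1}$. The norm of $L^2(\R,\R^d)$ is $\|\cdot\|$.
\item Limits are taken as $\eta\searrow0$, and inequalities are claimed for small $\eta$. Parameters such as $\delta,\gamma,\rho$ do not depend on $\eta$. The positive constants $c,C$ may change from line to line.
\item A positive integer $L=L(\eta)$ is \emph{subexponential} if $\eta\log L\to0$.
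\item A quantity is \emph{negligible} if it is $O(e^{-C/\eta})$ for every $C$, uniformly in the time parameters and in the starting point. We denote such quantities by $\fn$. An event is negligible if its probability is. A union of at most $e^{C/\eta}$ negligible events is negligible.
\end{itemize}

\section{Assumptions and main results}

Fix $H\in(1/4,1)$. Let $W$ be a two-sided $d$-dimensional BM and let $w$ be an independent $d'$-dimensional BM. Let $\cF_t$ be generated by the increments of $W$ and $w$ up to time $t$. For $u\in L^2(\R,\R^d)$ set
\[
(Ku)_t=c_H\int_\R\bigl\{(t-s)_+^{H-1/2}-(-s)_+^{H-1/2}\bigr\}u_s\,ds .
\]
Replacing $u_s\,ds$ by $dW_s$ gives an fBM $B$, which is standard for a suitable $c_H$. We denote its canonical rough path lift by $\mathbf B$. Our system, for $Z=(X,Y)\in\T^m\times\T^n$, is
\begin{equation}\label{SF}
\left\{
\begin{array}{lll}
X_t&=&x_0+\int_0^tf(X_s,Y_s)\,ds+\sqrt\eta\int_0^t\sigma(X_s)\,d\mathbf B_s,\\[3pt]
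Y_t&=&y_0+\ve^{-1}\int_0^tg(X_s,Y_s)\,ds+\ve^{-1/2}\int_0^th(X_s,Y_s)\,d^{\rm I}w_s .
\end{array}
\right.
\end{equation}
The first line is an RDE in which $Y$ is a parameter, and the second is an It\^o equation. For $1/3<H\le1/2$ this is the system of \cite[Section 4]{ina} with a small driver. Well-posedness is recalled in the appendix.

\medskip\noindent
{\bf (H1)} The coefficients $f,\sigma,g,h$ are smooth, and $\sigma\sigma^\top$ and $hh^\top$ are positive definite everywhere.

\medskip\noindent
Under {\bf (H1)} the fast equation with $x$ frozen has a unique invariant probability measure $\mu^x$, and $\bar f(x)=\int f(x,y)\mu^x(dy)$ is smooth. Recall from \cite{con} that $x$ is \emph{chain recurrent} for $\dot x=\bar f(x)$ if, for all $\delta,T>0$, one can go from $x$ to $x$ by finitely many orbit segments of duration at least $T$, each followed by a jump of size less than $\delta$.

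\medskip\noindent
{\bf (H2)} The set $\cC$ of chain recurrent points is finite, and hence consists of equilibria. The basins of attraction of the asymptotically stable equilibria $a_1,\dots,a_N$, where $N\ge2$, have dense union.

\medskip\noindent
{\bf (H3)} $\ve=\ve(\eta)>0$ satisfies $\ve/\eta\to0$.

\medskip
For a control $u\in L^2(\R,\R^d)$, consider the Young equation
\begin{equation}\label{skel}
d\phi_t=\bar f(\phi_t)\,dt+\sigma(\phi_t)\,d(Ku)_t .
\end{equation}
For $e,e'\in\cC$ we define
\begin{equation}\label{defV}
V(e,e')=\inf\Bigl\{\tfrac12\|u\|^2\ \Big|\ \mbox{\eqref{skel} has a solution on $\R$ with }\phi_{-\infty}=e,\ \phi_{+\infty}=e'\Bigr\}.
\end{equation}
Put $V_{ij}=V(a_i,a_j)$ and $V_i=\min_{j\ne i}V_{ij}$. We will see that $0<V_{ij}<\infty$ for $i\neq j$.

A \emph{$j$-tree} consists of one arrow $k\to l$ from every $k\in\{1,\dots,N\}\setminus\{j\}$, such that following the arrows always leads to $j$. Given $i$ and $\lambda>0$, let the weight of $k\to l$ be $V_{kl}$ if $l\ne i$, and $V_{ki}\wedge\lambda$ if $l=i$. Let $R_j(i,\lambda)$ be the least total weight of a $j$-tree, and let $\cM(i,\lambda)$ be the set of those $j$ which minimize $R_j(i,\lambda)$. Our first theorem identifies the metastable states on every exponential time scale.

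\begin{theorem}\label{thm1}
Assume {\bf (H1)}--{\bf (H3)} and let $x_0$ belong to the basin of $a_i$. Then, for all $\lambda,\rho>0$,
\[
\lim_{\eta\searrow0}\ e^{-\lambda/\eta}\int_0^{e^{\lambda/\eta}}
\PP\Bigl(\min_{j\in\cM(i,\lambda)}\dist(X_t,a_j)>\rho\Bigr)dt=0 .
\]
\end{theorem}

The memory of the noise may pull $X$ back after it has touched another well. We therefore count a transition only when $X$ stays in the new well for a while. Let $U_e$ be the open ball of radius $r$ around $e\in\cC$, and write $U_j=U_{a_j}$. We fix $r$ so small that the closures of these balls are disjoint and $\bar U_j$ lies in the basin of $a_j$. We also fix a subexponential $S\to\infty$, for instance $S=\lceil1/\eta\rceil$. We say that $X$ \emph{rests at $a_j$} at the integer time $t\ge 3S$ if it stays in $U_j$ during $[t-3S,t]$. For $x_0$ in the basin of $a_i$, let $\tau$ be the first time at which $X$ rests at a well other than $a_i$, and let $J$ be the index of that well.

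\begin{theorem}\label{thm2}
Assume {\bf (H1)}--{\bf (H3)}. There exist rates $k_{ij}=k_{ij}(\eta)\ge0$, $i\neq j$, independent of $(x_0,y_0)$, with the following properties. We write $k_i=\sum_{j\ne i}k_{ij}$.
\begin{enumerate}
\item[{\rm(1)}] $\lim\eta\log k_i=-V_i$ and $\limsup\eta\log k_{ij}\le-V_{ij}$.
\item[{\rm(2)}] If $x_0$ belongs to the basin of $a_i$, then for $t\ge0$ and $j\ne i$,
\[
\PP(k_i\tau\le t,\ J=j)-\frac{k_{ij}}{k_i}(1-e^{-t})\longrightarrow0 .
\]
In particular, $k_i\tau$ converges in law to a standard exponential variable, and $\eta\log\tau\to V_i$ in probability.
\item[{\rm(3)}] Let $\theta=1/\max_jk_j$ and let $\xi$ be the continuous-time Markov chain with jump rates $\theta k_{jl}$ started from $i$. If $x_0$ belongs to the basin of $a_i$, then for $0<t_1<\dots<t_\nu$ and all $j_1,\dots,j_\nu$,
\[
\PP(X_{\theta t_1}\in U_{j_1},\dots,X_{\theta t_\nu}\in U_{j_\nu})-\PP(\xi_{t_1}=j_1,\dots,\xi_{t_\nu}=j_\nu)\longrightarrow0 .
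\]
\end{enumerate}
\end{theorem}

\begin{remark}
(1) Taking $f$ independent of $y$, we see that both theorems apply to the averaged RDE $d\bar X=\bar f(\bar X)dt+\sqrt\eta\,\sigma(\bar X)d\mathbf B$. The numbers $V_{ij}$ depend only on this equation. In this sense the averaging principle of \cite{pix,ina} extends to all exponential time scales.

\noindent(2) For $H=1/2$ and without a fast component, the theorems reduce to results of the classical theory. As in \cite[Chapter 6]{fw}, and unlike \cite{ina}, we work on compact state spaces with nondegenerate noise. We do not compute the subexponential prefactor of $k_i$.
\end{remark}

\begin{remark}\label{rem.action}
The finite-time rate function of fBM on $[0,T]$ minimizes over the control before time $0$, but does not let that part of the control move the solution. In \eqref{defV} it does move the solution. The difference is visible for $d\phi=-\phi\,dt+d(Ku)$ on the real line. Let $\varrho$ be the covariance function of the stationary fractional Ornstein--Uhlenbeck process. Reaching level $1$ from $\phi_{-\infty}=0$ costs $1/(2\varrho(0))$. Reaching it at time $T$ from $\phi_0=0$ has finite-time rate $1/(2s_T)$, where
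\[
s_T=\varrho(0)(1+e^{-2T})-2e^{-T}\varrho(T).
\]
For $H<1/2$ one has $\varrho(T)<0$ for large $T$ \cite{ckm}. Thus the infimum over $T$ of the finite-time rate is strictly smaller than the cost on the whole axis.
\end{remark}

\begin{example}
Assumption {\bf (H2)} holds if $\bar f=-\nabla U$ for a Morse function $U$ with at least two local minima. Suppose that $N=2$ and $V_{12}<V_{21}$. Then $\cM(1,\lambda)=\{1\}$ for $\lambda<V_{12}$, and $\cM(1,\lambda)=\{2\}$ for $\lambda>V_{12}$. A change of time shows that multiplying $U$ by $\kappa>0$ multiplies $V_{ij}$ by $\kappa^{2H}$. So the exponent is not proportional to the height of the barrier when $H\neq1/2$.
\end{example}

\section{Review of fractional Brownian rough paths}

\subsection{Rough paths and Cameron--Martin paths}

Choose $p\in(1/H,4)$ and $q>q_0>\max\{1,(H+\frac12)^{-1}\}$ with $q\le p$ and $1/p+1/q>1$. This is possible since $H>1/4$. For a geometric rough path $\Xi$, let $\|\Xi\|_I$ be its homogeneous $p$-variation norm on the interval $I$. For a path $v$, let $\|v\|_I$ be its $q$-variation. We abbreviate $\|\cdot\|_k=\|\cdot\|_{[k,k+1]}$. The following facts can be found in \cite{cq}, \cite{fv06} and \cite[Chapters 9--12, 15]{fv}; for (R5) see \cite{pt,hai}.

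\begin{itemize}
\item[(R1)] The lifts of the dyadic piecewise linear interpolations of $B$ converge a.s.\ to $\mathbf B$ in $p$-variation on compact intervals. Moreover, $\PP(\|\mathbf B\|_{[s,s+\ell]}>R\ell^H)\le Ce^{-cR^2}$.
\item[(R2)] The translation $T_v\Xi$ is uniformly continuous in $(v,\Xi)$ on bounded sets. It satisfies $T_vT_{v'}=T_{v+v'}$ and $\|T_v\Xi\|_I\le C(\|\Xi\|_I+\|v\|_I)$. If a path has the lift $\Xi$ in the sense of (R1) and $v$ is continuous with finite $q_0$-variation, then their sum has the lift $T_v\Xi$.
\item[(R3)] Solutions of RDEs with smooth periodic coefficients are uniformly continuous in the driver on bounded sets. Let $\Theta_{s,t}$ be the flow of $dx=\sigma(x)d\Xi$. If $\|\Xi\|_{[s,t]}\le R$, then $\|\Theta_{s,t}^{\pm1}-{\rm id}\|_{C^3}\le C_R\|\Xi\|_{[s,t]}$. The derivative of $\Theta_{s,t}(x)$ under translation of $\Xi$ in a direction $v$ of bounded variation is $\int_s^t(\nabla\Theta_{s',t}\,\sigma)(\Theta_{s,s'}(x))\,dv_{s'}$.
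\item[(R4)] The map $u\mapsto Ku$ is bounded into the paths of finite $q_0$-variation on $[k,k+1]$, uniformly in $k$. It is compact for the $q$-variation norm.
\item[(R5)] $K$ is an isometry onto the Cameron--Martin space $\cH$ of $B$, which consists of the paths $v$, modulo constants, with
\[
\|v\|_\cH^2=C_H\int_\R|\omega|^{2H-1}|\widehat{\dot v}(\omega)|^2d\omega<\infty .
\]
The path $Ku$ is constant on $(-\infty,s]$ if and only if $u$ vanishes there.
\end{itemize}

\begin{lemma}\label{lem.CM}
{\rm(1)} If $\dot v$ is $C^1$ on an interval $I$ of length $\ell$ and vanishes outside it, then $\|v\|_\cH\le C\ell^{1-H}(\sup_I|\dot v|+\int_I|\ddot v|)$.

\noindent{\rm(2)} If $v,v'\in\cH$ have integrable derivatives whose supports are compact and at distance at least $D$, then $|\langle v,v'\rangle_\cH|\le CD^{-2H}\|\dot v\|_{L^1}\|\dot v'\|_{L^1}$.

\noindent{\rm(3)} For $v\in\cH$, the stopped paths $t\mapsto v_{(-T)\vee t\wedge T}$ converge to $v$ in $\cH$ as $T\to\infty$.
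\end{lemma}

\begin{proof}
For (1), use $|\widehat{\dot v}(\omega)|\le2(\ell\wedge|\omega|^{-1})(\sup_I|\dot v|+\int_I|\ddot v|)$. For (2), note that away from the origin the Fourier transform of $|\omega|^{2H-1}$ is a multiple of $|t|^{-2H}$. For (3), multiplication of $\dot v$ by the indicator of a half-line acts on $\widehat{\dot v}$ as a combination of the identity and a modulated Hilbert transform. This is bounded on $L^2(|\omega|^{2H-1}d\omega)$ by \cite{hmw}, since $|2H-1|<1$. The stopping maps are therefore uniformly bounded, and (3) follows from the density of the paths with $\dot v\in C_c^\infty$.
\end{proof}

\subsection{Memory and fresh noise}

From now on $\Xi$ is the dilation of $\mathbf B$ by $\sqrt\eta$, and the times $s,t,k$ indexing events are integers. After time $s$ we split the increments of $B$ as $B_t-B_s=\fm^s_t+\tilde B^s_t$, where
\[
\fm^s_t=c_H\int_{-\infty}^s\bigl\{(t-s')^{H-1/2}-(s-s')^{H-1/2}\bigr\}dW_{s'} .
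\]
The \emph{memory} $\fm^s$ is $\cF_s$-measurable and smooth on $(s,\infty)$. The $L^2(\PP)$-norms of its first two derivatives at time $t$ are $O((t-s)^{H-1})$ and $O((t-s)^{H-2})$. For $s\le t$ set
\[
M_{s,t}=\int_t^{t+1}|\dot\fm^s|+\int_{t+1}^\infty|\ddot\fm^s|,\qquad M_t=M_{t,t}.
\]
The total variation of $\fm^s$ on $[k,k+1]$ is at most $M_{s,t}$ for every $k\ge t$. We view $M_t$ as a seminorm of $dW$. Then $M_{s,t}$ is its value on the part of $dW$ before $s$. Let $\tilde M_{s,t}$ be its value on the part in $[s,t]$, so that $M_t\le M_{s,t}+\tilde M_{s,t}$ and $\tilde M_{s,t}\le M_t+M_{s,t}$. We write $M_t(u)$ for its value on $u_{s'}ds'$. The Minkowski and Schwarz inequalities give, for every integer $a\geq 0$,
\begin{gather}
\PP\bigl(M_{s,t}>R(1+t-s)^{H-1}\bigr)\le Ce^{-cR^2},\label{Mtail}\\
M_t(u)\le C\|u\mathbf 1_{[t-a,t]}\|+C(1+a)^{H-1}\|u\| .\label{Mu}
\end{gather}
In particular $M_t(u)\to0$ as $t\to\infty$. We call $t$ \emph{$\delta$-quiet} if $\sqrt\eta M_t\le\delta$.

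We need three facts about a centred Gaussian measure $P$; see \cite{led}. If $A$ is symmetric, then $P(A+v)\ge e^{-|v|^2/2}P(A)$, where $|v|$ is the Cameron--Martin norm. If $P(A)\ge1/2$, then $A+\{|v|\le R\}$ has inner measure at least $1-e^{-R^2/2}$ (Borell's inequality). A measurable seminorm which is $\kappa$-Lipschitz in Cameron--Martin directions exceeds its mean by $R$ with probability at most $e^{-R^2/(2\kappa^2)}$.

\begin{lemma}\label{lem.quiet}
For every $\delta>0$ the following events are negligible: {\rm(1)} $\sqrt\eta M_{s,t}>\delta$, for a given $t\ge s+S$; {\rm(2)} there is no $\delta$-quiet time in $(s,s+S]$.
\end{lemma}

\begin{proof}
(1) follows from \eqref{Mtail}, since $S\to\infty$. For (2), the seminorm $S^{-1}\sum_{s<t\le s+S}M_t$ has bounded mean. By \eqref{Mu} and the Schwarz inequality, its Lipschitz constant is at most $C\sqrt{a/S}+C(1+a)^{H-1}$ for every $a$, and so tends to $0$. Hence it exceeds $\delta/\sqrt\eta$ with negligible probability.
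\end{proof}

By (R2), the rough path $\tilde\Xi^s=T_{-\sqrt\eta\fm^s}\Xi$ on $[s,\infty)$ is the lift of $\sqrt\eta\tilde B^s$. Define
\[
\Gamma_s(\delta,L)=\bigl\{\|\tilde\Xi^s\|_k\le\delta\ \mbox{ and }\ \sqrt\eta\tilde M_{s,k+1}\le\delta\ \mbox{ for all }s\le k<s+L\bigr\}.
\]
For $u$ vanishing before $s$, let $\Gamma_s^u(\delta,L)$ be the event that $W-\eta^{-1/2}\int u$ belongs to $\Gamma_s(\delta,L)$. These events depend only on the increments of $W$ on $[s,s+L]$. By (R2), on $\Gamma^u_s(\delta,L)$ we have
\begin{equation}\label{close}
\|T_{-Ku}\Xi\|_k\le C(\delta+\sqrt\eta M_{s,t}),\qquad s\le t\le k<s+L .
\end{equation}

\begin{lemma}\label{lem.Gamma}
Let $L$ be subexponential and $\delta,b>0$. Then:
\begin{enumerate}
\item[{\rm(1)}] $\PP(\Gamma_s(\delta,L))\ge1-e^{-c\delta^2/\eta}$.
\item[{\rm(2)}] $\PP(\Gamma^u_s(\delta,L))\ge\frac12e^{-\|u\|^2/(2\eta)}$ for every $u$ vanishing before $s$.
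\item[{\rm(3)}] There is an event independent of $\cF_s$, of probability at least $1-e^{-b/\eta}$, on which $\Gamma_s^u(\delta,L)$ occurs for some $u$ vanishing before $s$ with $\frac12\|u\|^2\le b$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|\tilde\Xi^s\|_k\le C\sqrt\eta(\|\mathbf B\|_k+M_s)$. So (1) follows from (R1), \eqref{Mtail} and a union bound. The set $\Gamma_s(\delta,L)$ is symmetric and has probability at least $1/2$. The first two Gaussian facts give (2) and (3).
\end{proof}

The next lemma says that distant windows are independent up to a small \emph{relative} error.

\begin{lemma}\label{lem.mix}
Let $E$ be determined by the increments of $B$ and $w$ on $[s,s+L]$, and let $A\in\cF_{s-L'}$ with $L'\ge L\eta^{-2/(1-H)}$. Then
$\PP(A\cap E)=(1+o(1))\PP(A)\PP(E)+\fn$, uniformly in $A$ and $E$.
\end{lemma}

\begin{proof}
Put $s'=s-L'$, and let $Ku$ be the path with derivative $\dot\fm^{s'}\mathbf 1_{[s,s+L]}$. The control $u$ is $\cF_{s'}$-measurable and vanishes before $s$. By Lemma \ref{lem.CM}(1), $\|u\|\le CL^{1-H}M_{s',s-1}$. By \eqref{Mtail}, $\|u\|\le\eta$ outside a negligible event.

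On the window, the increments of $B$ are those of $\tilde B^{s'}+Ku$. Let $\tilde E$ be the event $E$ with $\tilde B^{s'}$ in place of $B$; it is independent of $\cF_{s'}$. By the Cameron--Martin formula,
\[
\PP(E\mid\cF_{s'})=\E\Bigl[\mathbf 1_{\tilde E}\exp\Bigl(\int u\,dW-\tfrac12\|u\|^2\Bigr)\Bigm|\cF_{s'}\Bigr].
\]
If $\|u\|\le\eta$, the set $\{|\int u\,dW|>\eta^{1/4}\}$ contributes a negligible amount, and elsewhere the density is $1+o(1)$. Thus $\PP(A\cap E)=(1+o(1))\PP(A)\PP(\tilde E)+\fn$. Compare this with the case $A=\Omega$.
\end{proof}

\section{Slow-fast system of rough differential equations}

\subsection{Deterministic aspects}

Let $\Phi^u_{s,t}$ be the flow of \eqref{skel}.

\begin{definition}
A continuous path $x$, defined on an interval with integer endpoints, is a \emph{$(\delta,u)$-orbit} if $\dist(x_t,\Phi^u_{k,t}(x_k))\le\delta$ for every unit interval $[k,k+1]$ in its domain and every $t\in[k,k+1]$. A control $u$ is \emph{simple of duration $T$} if $Ku$ is constant on $(-\infty,0]$ and on $[T,\infty)$.
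\end{definition}

By (R5), a simple control vanishes before time $0$. After time $T$, a $(\delta,u)$-orbit for such a control is a $(\delta,0)$-orbit.

\begin{lemma}\label{lem.stab}
Let $\rho>0$ and let $\cK$ be a compact subset of the basin of $a_j$. There are $\delta,T>0$ such that every $(\delta,0)$-orbit starting in $\cK$ is within $\rho$ of $a_j$ from time $T$ on. If it starts within $\delta$ of $a_j$, this holds at all times.
\end{lemma}

\begin{proof}
Choose $\rho'<\rho$ so that exact orbits starting within $\rho'$ of $a_j$ converge to $a_j$ and remain within $\rho/2$ of it. Choose an integer $T$ so that $\Phi^0_{0,T}$ maps $\cK$ and the closed $\rho'$-ball into the $\rho'/2$-ball. For small $\delta$, a $(\delta,0)$-orbit stays within $\rho'/2$ of an exact orbit during time $T$. Now iterate.
\end{proof}

\begin{lemma}\label{lem.simple}
For $e,e'\in\cC$ and $\gamma>0$ there is a simple control $u$, of some duration $T$, with $\Phi^u_{0,T}(e)=e'$ and $\frac12\|u\|^2\le V(e,e')+\gamma$. The function $V$ is finite and satisfies the triangle inequality, and $V_{ij}>0$ for $i\ne j$.
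\end{lemma}

\begin{proof}
Any smooth path $\psi$ on a unit interval solves \eqref{skel} when $v=Ku$ is given there by
\begin{equation}\label{invert}
\dot v=\sigma^+(\psi)(\dot\psi-\bar f(\psi)).
\end{equation}
Extend $\dot v$ by zero. Lemma \ref{lem.CM}(1) then shows that $V$ is finite.

Let $(\phi,u)$ be almost optimal in \eqref{defV}, and stop $Ku$ outside $[-T,T]$. On the two adjacent unit intervals, use \eqref{invert} to run along the segments from $e$ to $\phi_{-T}$ and from $\phi_T$ to $e'$. Since $\bar f(e)=\bar f(e')=0$, Lemma \ref{lem.CM}(1) and (3) show that the modified path tends to $Ku$ in $\cH$ as $T\to\infty$. A shift of time gives the first claim.

To prove the triangle inequality, add two simple controls, the second of which is shifted far to the right. The solution waits at the intermediate equilibrium, and the inner product of the two controls tends to $0$.

Finally, if $\|u\|$ is small, a solution of \eqref{skel} is a $(\delta,0)$-orbit by (R4). By Lemma \ref{lem.stab} it cannot go from $a_i$ to $a_j$.
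\end{proof}

The following proposition is uniform in the length of the orbit. This is essential, since the small errors in a long orbit could add up.

\begin{proposition}\label{prop.cost}
Let $i\ne j$ and $\gamma>0$. There are $\delta,S_0>0$ with the following property. If a $(\delta,u)$-orbit on $[0,T]$ stays in $U_i$ during $[0,S_0]$ and in $U_j$ during $[T-S_0,T]$, then $\frac12\|u\|^2\ge V_{ij}-\gamma$.
\end{proposition}

\begin{proof}
We first show that every solution $\phi$ of \eqref{skel} on $\R$ converges to points of $\cC$ at $\pm\infty$. The translates of $u$ tend weakly to $0$, so $\|Ku\|_k\to0$ as $k\to\pm\infty$ by (R4). If $x$ is a limit point of $\phi$ at $\pm\infty$, then for every $\delta$ there are arbitrarily long pieces of $\phi$ which are $(\delta,0)$-orbits and begin and end near $x$. Hence $x\in\cC$. The limit set is connected, so it is a single point.

Suppose that the proposition fails. Then there are $b<V_{ij}$, $\delta_\nu\to0$, $S_\nu\to\infty$, and $(\delta_\nu,u^\nu)$-orbits $x^\nu$ on $[0,T_\nu]$ with $\frac12\|u^\nu\|^2\le b$, which stay in $U_i$ during $[0,S_\nu]$ and in $U_j$ during $[T_\nu-S_\nu,T_\nu]$. We pass to subsequences freely.

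Set $e_0=a_i$ and $t^0_\nu=0$. Suppose that $e_{l-1}\ne a_j$ and times $t^{l-1}_\nu$ are given, such that $x^\nu$ stays in $U_{e_{l-1}}$ after $t_\nu^{l-1}$ for a time tending to infinity. Let $s^l_\nu$ be the integer part of the next exit time from this ball. Then $s^l_\nu\le T_\nu-S_\nu$. We may assume that $u^\nu(s_\nu^l+\cdot)$ converges weakly to some $u^{(l)}$, and that $x^\nu(s_\nu^l+k)$ converges for every integer $k$. By (R3) and (R4), $x^\nu(s^l_\nu+\cdot)$ converges locally uniformly to a solution $\phi^l$ of \eqref{skel} on $\R$ with control $u^{(l)}$.

This solution lies in $\bar U_{e_{l-1}}$ at negative times and meets $\partial U_{e_{l-1}}$. In particular $\phi^l_{-\infty}=e_{l-1}$. Put $e_l=\phi^l_{+\infty}$. Choose $T'>0$ after which $\phi^l$ stays within $r/2$ of $e_l$, and put $t^l_\nu=s^l_\nu+T'$. Then $x^\nu$ stays in $U_{e_l}$ after $t_\nu^l$ for a time tending to infinity. So we can repeat the construction, unless $e_l=a_j$.

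The differences $s^{l+1}_\nu-s^l_\nu$ tend to infinity. Restricting $u^\nu$ to disjoint windows around these times gives
\begin{equation}\label{energy}
\sum_l\tfrac12\|u^{(l)}\|^2\le b .
\end{equation}

We claim that the construction stops. Otherwise $\|u^{(l)}\|\to0$, and some $e\in\cC$ equals $e_{l-1}$ for infinitely many $l$. The corresponding $\phi^l$ pass through points of $\partial U_e$, which accumulate at some $x\in\partial U_e$. Concatenating long pieces of consecutive $\phi^l$ with large $l$, we obtain for every $\delta$ arbitrarily long $(\delta,0)$-orbits which begin and end near $x$. Then $x\in\cC$, contrary to the choice of $r$.

Thus $e_l=a_j$ for some $l$. The triangle inequality and \eqref{energy} give $V_{ij}\le\sum_lV(e_{l-1},e_l)\le b$, a contradiction.
\end{proof}

\subsection{Probabilistic aspects}

The fast component enters this subsection only through the next lemma.

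\begin{lemma}\label{lem.link}
Let $R,\delta'>0$. There are $\delta>0$ and events $\cN_k$, with $\PP(\cN_k\mid B,\cF_k)\le\fn$, such that the following holds outside $\cN_k$. The path $X$ is a $(\delta',u)$-orbit on $[k,k+1]$ for every $u$ with $\|u\|\le R$ and $\|T_{-Ku}\Xi\|_k\le\delta$.
\end{lemma}

\begin{proof}
If such a $u$ exists and $\delta\le1$, then $\|\Xi\|_k\le R'$ for some $R'=R'(R)$. Let $\bar X$ solve the averaged RDE on $[k,k+1]$ with $\bar X_k=X_k$. By (R2) and (R3), it is within $\delta'/2$ of $\Phi^u_{k,\cdot}(X_k)$ if $\delta$ is small. Let $\cN_k$ be the event that $\|\Xi\|_k\le R'$ and $\sup_{[k,k+1]}\dist(X,\bar X)>\delta'/2$. By Lemma \ref{lem.av}, its conditional probability is at most $Ce^{-c/\ve}$. This is negligible by {\bf (H3)}.
\end{proof}

We say that $X$ \emph{passes from $a_i$ to $a_j$} in an interval if that interval contains two subintervals of length $S$ with integer endpoints, such that $X$ stays in $U_i$ during the earlier one and in $U_j$ during the later one.

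\begin{proposition}\label{prop.up}
Let $i\ne j$ and $\gamma>0$, let $\delta$ be small enough and let $L$ be subexponential. Let $E$ be one of the following events:
\begin{itemize}
\item[{\rm(a)}] $X$ passes from $a_i$ to $a_j$ in $[s,s+L]$;
\item[{\rm(b)}] $\dist(X_s,a_i)\le\delta$, and $X$ rests at $a_j$ at some time in $[s+3S,s+L]$.
\end{itemize}
Then, for every $A\in\cF_s$ on which $s$ is $\delta$-quiet,
\[
\PP(A\cap E)\le e^{-(V_{ij}-\gamma)/\eta}\,\PP(A)+\fn .
\]
\end{proposition}

\begin{proof}
We may assume that $b=V_{ij}-\gamma>0$. Consider the intersection of $A$ with the event of Lemma \ref{lem.Gamma}(3). By \eqref{close} and Lemma \ref{lem.link}, outside a negligible subset of it, $X$ is a $(\delta',u)$-orbit on $[s,s+L]$. Here $u$ vanishes before $s$, $\frac12\|u\|^2\le b$, and $\delta'$ is as small as we like when $\delta$ is small. Proposition \ref{prop.cost}, with $\gamma/2$ in place of $\gamma$, excludes (a). For (b), first extend the orbit to the past by the constant $a_i$, with a linear interpolation on $[s-1,s]$.
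\end{proof}

\begin{lemma}\label{lem.stay}
For $\rho>0$ there are $\delta,c>0$ with the following property. Let $L$ be subexponential, and let $A\in\cF_s$ be an event on which $s$ is $\delta$-quiet and $\dist(X_s,a_j)\le\delta$. Then
\[
\PP\Bigl(A\cap\Bigl\{\sup_{[s,s+L]}\dist(X,a_j)>\rho\Bigr\}\Bigr)\le e^{-c/\eta}\,\PP(A)+\fn .
\]
\end{lemma}

\begin{proof}
Combine Lemma \ref{lem.Gamma}(1) and \eqref{close}, for $u=0$, with Lemmas \ref{lem.link} and \ref{lem.stab}.
\end{proof}

We call $t$ \emph{$(\delta,j)$-regular} if it is $\delta$-quiet, $\dist(X_t,a_j)\le\delta$, and $X$ rests at $a_j$ at time $t$. It is \emph{$\delta$-regular} if this holds for some $j$. These are the times at which we restart.

\begin{proposition}\label{prop.low}
Let $u$ be a simple control of duration $T$, and let $\cK$ be a compact set which $\Phi^u_{0,T}$ maps into the basin of $a_j$. There is $\delta_0>0$ such that for every $\delta>0$ one can find $\delta_1>0$ with the following property. Outside a negligible event, if $s$ is $\delta_0$-quiet, $X_s\in\cK$, and $\Gamma_s^{u(\cdot-s)}(\delta_1,4S)$ occurs, then $s+4S$ is $(\delta,j)$-regular.
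\end{proposition}

\begin{proof}
We may take $T$ to be an integer and $\delta_1\le\delta_0$. By \eqref{close} and Lemma \ref{lem.link}, $X$ is a $(\delta',u(\cdot-s))$-orbit on $[s,s+4S]$, where $\delta'$ is small when $\delta_0$ is. Hence $X_{s+T}$ lies in a fixed compact subset of the basin. By Lemma \ref{lem.stab}, $X$ stays in $U_j$ during $[s+S,s+4S]$. This fixes $\delta_0$.

By Lemma \ref{lem.quiet}(1) we may assume that $\sqrt\eta M_{s,t}\le\delta_1$ for $t=s+S$ and $t=s+4S$. By \eqref{close}, $X$ is then a $(\delta'',0)$-orbit on $[s+S,s+4S]$, where $\delta''$ is small when $\delta_1$ is. Lemma \ref{lem.stab} gives $\dist(X_{s+4S},a_j)\le\delta$ for small $\delta_1$. Finally, $\sqrt\eta M_{s+4S}\le2\delta_1+M_{4S}(u)\le\delta$ by \eqref{Mu}.
\end{proof}

\begin{proposition}\label{prop.G}
There is a subexponential $G\ge4S$ such that, for every $\delta>0$, the event that $(s,s+G]$ contains no $\delta$-regular time is negligible.
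\end{proposition}

\begin{proof}
Fix $\delta,\gamma>0$. For $x\in\T^m$, assumption {\bf (H2)} provides a smooth path from $x$ into one of the basins which is arbitrarily $C^2$-close to $\Phi^0_{0,\cdot}(x)$ on $[0,1]$. By \eqref{invert} and Lemma \ref{lem.CM}(1), it is produced by a simple control with $\frac12\|u\|^2\le\gamma$. The same control sends a neighbourhood of $x$ into that basin. By compactness, finitely many pairs $(u,\cK)$ as in Proposition \ref{prop.low} cover $\T^m$. We take $\delta_0$ and $\delta_1$ common to all of them.

Make trials at successive $\delta_0$-quiet times after $s$, each being the first one which is at least $4S$ later than the preceding one. By Lemma \ref{lem.quiet}(2), outside a negligible event the gaps before time $s+e^{2\gamma/\eta}$ are at most $5S$. At a trial time $t$, choose $(u,\cK)$ with $X_t\in\cK$, and call the trial a success if $\Gamma_t^{u(\cdot-t)}(\delta_1,4S)$ occurs. By Lemma \ref{lem.Gamma}(2), each trial succeeds with conditional probability at least $\frac12e^{-\gamma/\eta}$. So the failure of the first $\lfloor e^{2\gamma/\eta}/(6S)\rfloor$ trials is negligible.

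By Proposition \ref{prop.low}, the claim holds for this $\delta$ with $e^{2\gamma/\eta}$ in place of $G$. A diagonal argument with $\delta,\gamma\searrow0$ gives $G$.
\end{proof}

\section{Proof of main results}

\subsection{Metastable states}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $\gamma>0$. For each pair $j\ne l$ choose a simple control as in Lemma \ref{lem.simple}. It sends a small closed ball around $a_j$ into the basin of $a_l$. Choose $\delta$ so small that Propositions \ref{prop.up} and \ref{prop.low} and Lemma \ref{lem.stay} apply at $\delta$-regular times.

By Proposition \ref{prop.low} with $u=0$, the time $T_0=4S$ is $(\delta,i)$-regular with probability tending to one. Let $\PP_0$ be $\PP$ conditioned on this event, and put $L=4S+G$ and $\iota_0=i$. Let $T_{k+1}$ be the first $\delta$-regular time in $[T_k+4S,T_k+L]$, and let $\iota_{k+1}$ be the index of its well. If there is no such time, put $T_{k+1}=T_k+L$ and $\iota_{k+1}=\iota_k$. By Proposition \ref{prop.G}, the event that this happens for some $k\le e^{2\lambda/\eta}$ is negligible.

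We decompose according to the value of $T_k$. Proposition \ref{prop.up}(b) gives an upper bound, and Proposition \ref{prop.low} with Lemma \ref{lem.Gamma}(2) gives a lower bound. For $j\ne l$ and $k\le e^{2\lambda/\eta}$, they read
\begin{equation}\label{flux}
e^{-(V_{jl}+2\gamma)/\eta}\,\PP_0(\iota_k=j)-\fn\le\PP_0(\iota_k=j,\iota_{k+1}=l)\le e^{-(V_{jl}-\gamma)/\eta}\,\PP_0(\iota_k=j)+\fn .
\end{equation}

The sequence $(\iota_k)$ is not Markov, but its discounted occupation measure is invariant for a stochastic matrix. Let $\kappa=e^{-\lambda/\eta}$ and
\[
\pi_j=\kappa\sum_{k\ge0}(1-\kappa)^k\PP_0(\iota_k=j),\qquad
\Pi_{jl}=\kappa\sum_{k\ge0}(1-\kappa)^{k+1}\PP_0(\iota_k=j,\iota_{k+1}=l).
\]
The terms with $k>e^{2\lambda/\eta}$ contribute a negligible amount. By \eqref{flux} with $k=0$, we have $\pi_j\ge e^{-C/\eta}$ for all $j$. Moreover,
\[
\sum_l\Pi_{jl}=(1-\kappa)\pi_j,\qquad\pi_l=\kappa\mathbf 1_{\{l=i\}}+\sum_j\Pi_{jl}.
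\]
Hence $\pi$ is the invariant distribution of the stochastic matrix $Q_{jl}=\Pi_{jl}/\pi_j+\kappa\mathbf 1_{\{l=i\}}$. By \eqref{flux}, for $j\ne l$ the number $-\eta\log Q_{jl}$ is within $3\gamma$ of the weight of the arrow $j\to l$.

The tree formula \cite[Chapter 6, Lemma 3.1]{fw} states that $\pi_j$ is proportional to the sum over all $j$-trees of the product of the $Q_{kl}$ along the arrows. Therefore
\[
\eta\log\pi_j\le\min_lR_l(i,\lambda)-R_j(i,\lambda)+7N\gamma .
\]
For small $\gamma$ this gives $\pi_j\le e^{-c/\eta}$ whenever $j\notin\cM(i,\lambda)$.

The intervals $[T_k,T_k+L]$ with $k\le1/\kappa$ cover $[4S,1/\kappa]$, and $(1-\kappa)^k\ge1/3$ for these $k$. By Lemma \ref{lem.stay}, $X$ leaves the $\rho$-ball around $a_{\iota_k}$ during the $k$-th interval with probability at most $e^{-c/\eta}$. Under $\PP_0$, the expected fraction of time in the theorem is therefore at most
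\[
4S\kappa+CL\Bigl(\sum_{j\notin\cM(i,\lambda)}\pi_j+e^{-c/\eta}\Bigr).
\]
This tends to $0$.
\end{proof}

\subsection{Coupling}

Let $\ell\in(0,1/2]$ and $\ell_\nu=2^{-\nu}\ell$. The intervals $I_\nu=[\ell-2\ell_\nu,\ell-\ell_\nu]$, $\nu\ge1$, fill $[0,\ell)$. For a sequence $\zeta=(\zeta_\nu)$ in $\R^d$, let $v(\zeta)$ be the path which is constant outside $[0,\ell]$ and linear on each $I_\nu$, with increment $c_*\nu^{-1}\ell_\nu^H\zeta_\nu$. The constant $c_*\in(0,1]$ will depend only on $H$ and $d$. If $\zeta$ is a standard Gaussian sequence, the total variation of $v(\zeta)$ has Gaussian tails at scale $\ell^H$.

\begin{lemma}\label{lem.doeblin}
There are $\rho_0,\ell_0,C_0>0$ such that the following holds for $\ell\le\ell_0$. Let $\hat\Xi$ be a deterministic geometric rough path with $\|\hat\Xi\|_{[0,\ell]}\le\rho_0$, and let $\zeta$ be a standard Gaussian sequence independent of $w$. Let $P_z$ be the law of $Z_\ell$ for the system started from $z$ and driven by $T_{\sqrt\eta v(\zeta)}\hat\Xi$ in place of $\Xi$. If $z=(x,y)$ and $z'=(x',y')$ satisfy $\dist(x,x')\le2\ell$, then $P_z\wedge P_{z'}$ has mass at least
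\[
\vartheta=\exp(-C_0\ell^{2-2H}/\eta).
\]
\end{lemma}

\begin{proof}
We let $Z$ start from $z$ with noise $(\zeta,w)$, and $Z'$ from $z'$ with a shifted noise $(\zeta',w')$. The variable $\zeta_\nu$ is revealed at the left endpoint of $I_\nu$. Let $\nu_*$ be the first index with $\sqrt\eta\,\nu^{-1}\ell_\nu^H|\zeta_\nu|>\rho_0$. Then $\PP(\nu_*=\infty)\to1$.

\emph{The slow components.} Let $X_{(\nu)}$ and $X'_{(\nu)}$ be the positions at the left endpoint of $I_\nu$, and let $\Delta_\nu$ be their distance. Put $\zeta'_\nu=\zeta_\nu+\alpha_\nu$, where $\alpha_\nu=0$ for $\nu>\nu_*$ and otherwise
\[
\sqrt\eta\,c_*\nu^{-1}\ell_\nu^H\alpha_\nu=\sigma^+(X_{(\nu)})(X_{(\nu)}-X'_{(\nu)}).
\]
Thus $\alpha_\nu$ is determined before $\zeta_\nu$ is revealed.

Let $\nu<\nu_*$, and suppose $\Delta_\nu$ is small. On $I_\nu$ the first driver has norm at most $C\rho_0$, and the second is its translate by a linear path of size at most $C\Delta_\nu$. By \eqref{drift}, each slow component is within $C\ell_\nu$ of its driftless flow, whatever the fast component does. By (R3), the derivative of this flow is ${\rm Id}+O(\rho_0+\Delta_\nu)$ in the initial point, and $\sigma(X_{(\nu)})+O(\rho_0+\Delta_\nu)$ in the increment of the linear path. The leading terms cancel by the choice of $\alpha_\nu$, so
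\[
\Delta_{\nu+1}\le C\ell_\nu+C(\rho_0+\Delta_\nu)\Delta_\nu .
\]
For small $\rho_0$ and $\ell_0$, induction gives $\Delta_\nu\le C\ell_\nu$ for $\nu\le\nu_*$. It follows that $|X_t-X'_t|\le C(\ell-t)$ up to the left endpoint of $I_{\nu_*}$, and
\begin{equation}\label{costX}
\sum_\nu|\alpha_\nu|^2\le C\eta^{-1}\sum_\nu\nu^2\ell_\nu^{2-2H}\le C\ell^{2-2H}/\eta .
\end{equation}

\emph{The fast components.} At time $\ell-\ve$, lift $Y$ and $Y'$ so that $Y-Y'$ is bounded. Put $dw'=dw+\beta_t\,dt$, where
\[
\beta_t=2\sqrt\ve\,h^+(Z'_t)\frac{Y_t-Y'_t}{\ell-t}
\]
from time $\ell-\ve$ up to the left endpoint of $I_{\nu_*}$, and $\beta_t=0$ otherwise. While the feedback acts, set $s=(\ell-t)/\ve\le1$ and $\Upsilon=|Y_t-Y'_t|^2/s^2$. The coefficients $g$ and $h$ at $Z_t$ and $Z'_t$ differ by at most $C(|Y_t-Y'_t|+s)$. It\^o's formula gives
\[
d\Upsilon\le\ve^{-1}\bigl\{-2\Upsilon/s+C(\Upsilon+1)\bigr\}dt+d(\mbox{local martingale}).
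\]
By Gronwall's inequality, the stopped process $\Upsilon$ has bounded expectation. Hence $\E\int|\beta_t|^2dt\le C$. Moreover $Y_\ell=Y'_\ell$, and so $Z_\ell=Z'_\ell$, on $\{\nu_*=\infty\}$.

\emph{Conclusion.} Let $P'$ be the law of $Z'_\ell$. Its total variation distance from $P_z$ is at most $1/4$. By Girsanov's theorem and \eqref{costX}, the relative entropy of the law of $(\zeta',w')$ with respect to that of $(\zeta,w)$ is at most $\Lambda=C\ell^{2-2H}/\eta$. The same bound then holds for $P'$ with respect to $P_{z'}$. By Markov's inequality, $dP'/dP_{z'}\le e^{4(\Lambda+1)}$ on a set of $P'$-measure at least $3/4$. Therefore $P_z\wedge P_{z'}$ has mass at least $\frac12e^{-4(\Lambda+1)}$.
\end{proof}

We now find many such variables $\zeta$ inside fBM.

\begin{lemma}\label{lem.split}
Let $n_*\geq 1$ and $D\ge2+n_*^{1/(2H)}$ be integers, and put $t_k=t_0+kD$. For a suitable $c_*$, and after enlarging the probability space, we can write
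\[
B=\hat B+\sum_{k<n_*}v(\zeta^k)(\cdot-t_k),
\]
where the $\zeta^k$ are standard Gaussian sequences, and $\hat B$, $w$, $\zeta^0,\dots,\zeta^{n_*-1}$ are independent.
\end{lemma}

\begin{proof}
For square summable sequences $a=(a^k)$, let $\mathcal Aa=\sum_kv(a^k)(\cdot-t_k)$. By Lemma \ref{lem.CM}(1) and the Schwarz inequality, both the $\cH$-norm and the total variation of $v(a^k)$ are at most $Cc_*|a^k|$. By Lemma \ref{lem.CM}(2),
\[
\|\mathcal Aa\|_\cH^2\le Cc_*^2(1+n_*D^{-2H})|a|^2\le|a|^2
\]
if $c_*$ is small. Let $\mathcal A^*B$ be the sequence of Wiener integrals associated with the images under $\mathcal A$ of the basis vectors. With an independent standard Gaussian sequence $\zeta^\circ$, put $\zeta=\mathcal A^*B+(1-\mathcal A^*\mathcal A)^{1/2}\zeta^\circ$. This sequence is standard Gaussian, and it is uncorrelated with $\hat B=B-\mathcal A\zeta$.
\end{proof}

\subsection{Kramers' law}

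Let $\iota(t)$ be the index of the well at which $X$ last rested up to time $t$. Before the first rest, it is the index of the initial basin. Put $G_1=G+3S$ and $G_0=G_1+S$. For $i\ne j$, let $F^{ij}_t$ be the following event: $X$ rests at $a_j$ at time $t$, it rests at some time in $[t-G,t-1]$, and the last such rest is at $a_i$. This event depends only on the path on $[t-G_1,t]$. By Proposition \ref{prop.G}, it coincides with $\{\iota(t-1)=i,\iota(t)=j\}$ up to a negligible event.

We collect four estimates. They hold for every $\gamma>0$ and $\rho>0$. First, apply Proposition \ref{prop.up}(a) at the first quiet time in $(t-G_0,t-G_1]$, which exists by Lemma \ref{lem.quiet}. For $t\ge G_0$ this gives
\begin{equation}\label{one}
\PP(F^{ij}_t)\le\PP(X\mbox{ passes from $a_i$ to $a_j$ in }[t-G_1,t])\le e^{-(V_{ij}-\gamma)/\eta}.
\end{equation}

Second, for $t\ge L+G_0+2S$ and any positive integer $L$,
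\begin{equation}\label{two}
\PP\bigl(\iota(t-L)=i',\ \iota\mbox{ changes in }(t-L,t),\ F^{ij}_t\bigr)\le L\,e^{-(V_{i'}+V_i-\gamma)/\eta}+L\fn .
\end{equation}
To see this, let $s$ be the time of the first change and let $t'\ge s$ be the last rest before $t$, which is at $a_i$. Outside a negligible event, $X$ passes from $a_{i'}$ to another well in $[s-2S-G_1,s-2S]$, and there is a quiet time $s'\in(t'-2S,t'-S]$. The first passage is $\cF_{s'}$-measurable, and $X$ passes from $a_i$ to $a_j$ in $[s',s'+G_1]$. Apply Proposition \ref{prop.up}(a) at $s'$ and then \eqref{one}, both with $\gamma/3$, and sum over $s$ and $s'$.

Third, apply Lemma \ref{lem.stay} at the first regular time in $(t-G,t]$. For $t\ge G$ this gives
\begin{equation}\label{near}
\PP\bigl(\dist(X_t,a_{\iota(t)})>\rho\bigr)\le e^{-c(\rho)/\eta}.
\end{equation}

Fourth, we need a version of \eqref{one} which involves only the noise. Let $\cE_t$ be the event that no $u$ with $\frac12\|u\|^2\le V_i-\gamma$ satisfies $\|T_{-Ku}\Xi\|_k\le\delta$ for all $t-G_1\le k<t$. Its complement is closed by (R2) and (R4), and it depends only on the increments of $B$ on $[t-G_1,t]$. Let $P^B_z$ be the law, given $B$, of the system started from $z$ at time $t-G_0$. For small $\delta$ and all $A\in\cF_{t-G_0}$,
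\begin{equation}\label{noise}
\sup_zP_z^B(F^{ij}_t)\le\mathbf 1_{\cE_t}+\fn,\qquad\PP(A\cap\cE_t)\le e^{-(V_i-\gamma)/\eta}\,\PP(A)+\fn .
\end{equation}
The first bound follows from Lemma \ref{lem.link} and Proposition \ref{prop.cost}. The second follows from Lemma \ref{lem.Gamma}(3) and \eqref{close}, applied at the first sufficiently quiet time in $(t-G_0,t-G_1]$.

The next proposition says that the rate of leaving a well does not depend on the past. Put $V_*=\min_iV_i$.

\begin{proposition}\label{prop.rate}
There are $c>0$, integers $G_*$ with $2G_0\le G_*\le e^{V_*/(4\eta)}$, and numbers $k_{ij}\ge0$ with $\limsup\eta\log k_{ij}\le-V_{ij}$, such that the following holds. If $t\ge2G_*$ and $A\subset\{\iota(t-G_*)=i\}$ is determined by $Z$ on $[0,t-G_*]$, then, uniformly in $t$ and $A$,
\[
\PP(A\cap F^{ij}_t)=(1+o(1))\,k_{ij}\,\PP(A)+O(e^{-(V_i+c)/\eta}).
\]
\end{proposition}

\begin{proof}
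Let $\ell\le\ell_0$ be small and let $\vartheta$ be as in Lemma \ref{lem.doeblin}. Put
\[
n_*=\lceil\vartheta^{-2}\rceil,\quad D=2+\lceil n_*^{1/(2H)}\rceil,\quad G_2=2G_0+n_*D,\quad G_*=G_2+\lceil G_2\eta^{-2/(1-H)}\rceil .
\]
For small $\ell$ we have $G_*\le e^{V_*/(4\eta)}$. Let $Z^*$ solve \eqref{SF} with the same noise, starting from $(a_i,0)$ at time $t-G_2$. Let $F$ and $F^*$ be the event $F^{ij}_t$ for $Z$ and for $Z^*$, respectively, and define $k_{ij}=\PP(F^*)$. By stationarity this does not depend on $t$, and \eqref{one} gives the upper bound on $k_{ij}$. By Lemma \ref{lem.mix},
\[
\PP(A\cap F^*)=(1+o(1))k_{ij}\PP(A)+\fn .
\]
It remains to compare $F$ with $F^*$.

Apply Lemma \ref{lem.split} with $t_0=t-G_2+G_0$, so that $t_{n_*}=t-G_0$. Let $\cG$ be generated by $\hat B$ and by $w$ up to time $t_0$. The increments of $B$ and $\hat B$ agree outside $[t_0,t_{n_*}]$. Hence $A$, $\cE_t$, $Z_{t_0}$ and $Z^*_{t_0}$ are $\cG$-measurable.

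Let $\hat\Xi$ be the lift of $\sqrt\eta\hat B$, and let $\hat\Omega\in\cG$ be the event that $\|\hat\Xi\|_{[t_k,t_k+\ell]}\le\rho_0$ for all $k<n_*$. By (R1), (R2) and the Gaussian tail of the variation of $v(\zeta)$,
\[
\PP(\hat\Omega^c)\le Cn_*\exp\bigl(-c\rho_0^2/(\eta\ell^{2H})\bigr)\le e^{-2\max_lV_l/\eta}
\]
if $\ell$ is small. We now fix $\ell$.

Given $\cG$, the sequences $(Z_{t_k})$ and $(Z^*_{t_k})$ are Markov chains with the same transition kernels. Couple them maximally at every step, and keep them together once they meet. On $\hat\Omega$, by Lemma \ref{lem.doeblin}, they meet with probability at least $\vartheta$ in every step which starts with both slow components within $\ell$ of $a_i$. Let
\[
O_k=\{\dist(X_{t_k},a_i)>\ell\},\qquad O^*_k=\{\dist(X^*_{t_k},a_i)>\ell\}.
\]
We apply Markov's inequality to the number of steps which do not start in this way. On $\hat\Omega$, the total variation distance between the conditional laws of $Z_{t_{n_*}}$ and $Z^*_{t_{n_*}}$ is then at most
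\[
(1-\vartheta)^{n_*/2}+\frac2{n_*}\sum_{k<n_*}\bigl\{\PP(O_k\mid\cG)+\PP(O^*_k\mid\cG)\bigr\}.
\]
The first term is negligible. The difference $|\PP(F\mid\cG)-\PP(F^*\mid\cG)|$ is at most this distance times $\sup_zP^B_z(F)$. Both parts of \eqref{noise} now give
\begin{align*}
|\PP(A\cap F)-\PP(A\cap F^*)|
&\le2\max_k\bigl\{\PP(A\cap O_k\cap\cE_t)+\PP(O^*_k\cap\cE_t)\bigr\}+\PP(\hat\Omega^c)+\fn\\
&\le2e^{-(V_i-\gamma)/\eta}\max_k\bigl\{\PP(A\cap O_k)+\PP(O^*_k)\bigr\}+\PP(\hat\Omega^c)+\fn .
\end{align*}

On $A\cap O_k$, either $\iota$ leaves $i$ during $(t-G_*,t_k]$, or $X_{t_k}$ is at distance more than $\ell$ from $a_{\iota(t_k)}$. By \eqref{one} and \eqref{near},
\[
\PP(A\cap O_k)\le NG_*e^{-(V_i-\gamma)/\eta}+e^{-c(\ell)/\eta}+\fn\le e^{-c_1/\eta},
\]
where $c_1>0$ does not depend on $\gamma\le V_*/4$. A bound of the same form holds for $O_k^*$. Indeed, by \eqref{Mtail} and Lemma \ref{lem.stay}, $X^*$ leaves $U_i$ during its first $G_0$ units of time with probability at most $e^{-c/\eta}$, and afterwards \eqref{one} and \eqref{near} apply. Taking $\gamma<c_1/2$ completes the proof.
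\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $x_0$ belong to the basin of $a_i$. By Proposition \ref{prop.low} with $u=0$ and Lemma \ref{lem.stay}, we have $\PP(\tau\le G_0)\to0$. By \eqref{one} it follows that $\PP(\tau\le2G_*)\to0$.

Let $t\ge2G_*$ and $A=\{\tau>t-G_*\}$. Up to a negligible event, $\{\tau=t,J=j\}$ is contained in $A\cap F_t^{ij}$. The difference is controlled by \eqref{two} with $i'=i$ and $L=G_*$. Proposition \ref{prop.rate} therefore gives, for some $c>0$,
\begin{equation}\label{hazard}
\PP(\tau=t,J=j)=(1+o(1))k_{ij}\,\PP(\tau>t-G_*)+O(e^{-(V_i+c)/\eta}).
\end{equation}

(1) Only the lower bound on $k_i$ remains. Let $s=2G_*$. With probability tending to one, $\tau>s$, the time $s$ is $\delta_0$-quiet, and $X_s$ lies in any prescribed ball around $a_i$; see \eqref{Mtail} and \eqref{near}. Choose $j$ with $V_{ij}=V_i$. Lemma \ref{lem.simple}, Proposition \ref{prop.low} and Lemma \ref{lem.Gamma}(2) give
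\[
\PP(s<\tau\le s+4S)\ge\tfrac15e^{-(V_i+\gamma)/\eta}
\]
for every $\gamma>0$. By \eqref{hazard}, the left side is at most $4S(2k_i+Ce^{-(V_i+c)/\eta})$. Hence $\liminf\eta\log k_i\ge-V_i$.

(2) By (1), the error in \eqref{hazard} is $o(k_i)$, and $k_iG_*\to0$. Together with \eqref{one}, this shows that
\[
\PP(\tau=t,J=j)=k_{ij}\,\PP(\tau>t-1)+o(k_i)
\]
uniformly in $t>2G_*$. Summing over $j$ and solving the recursion, we get $\PP(\tau>t)=(1-k_i)^t+o(1)$ uniformly in $t$. We insert this in the last display and sum over $t$ to obtain (2).

(3) By (1), $\eta\log\theta\to V_*$. Let $A$ be determined by $Z$ on $[0,s]$, where $s\ge2G_*$, and put $\pi_j(t)=\PP(A\cap\{\iota(t)=j\})$. By \eqref{one}, $\iota$ changes in a given interval of length $G_*$ after time $G_0$ with probability $o(1)$. For $t\ge s+G_*$, split $A\cap F_t^{jl}$ according to the value of $\iota(t-G_*)$. By \eqref{two}, the values other than $j$ contribute $o(1/\theta)$. Proposition \ref{prop.rate} then gives
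\[
\PP\bigl(A\cap\{\iota(t-1)=j,\ \iota(t)=l\}\bigr)=k_{jl}\,\pi_j(t-1)+o(1/\theta),\qquad j\ne l .
\]
Let $Q$ be the stochastic matrix with off-diagonal entries $k_{jl}$. We have shown that $\pi(t)=\pi(t-1)Q+o(1/\theta)$. Hence $\pi(t)=\pi(s)Q^{t-s}+o(1)$ whenever $t-s=O(\theta)$. Since $k_j\le1/\theta\to0$, the matrix $Q^{\lfloor\theta t'\rfloor}$ differs by $o(1)$ from the transition matrix of $\xi$ at time $t'$. Induction over $t_1,\dots,t_\nu$, starting from $\PP(\iota(2G_*)=i)\to1$, proves the claim for $\iota(\theta\,\cdot)$. The estimate \eqref{near}, whose proof also applies at non-integer times, transfers it to $X$.
\end{proof}

\appendix
\section{Frozen SDE and averaging on a unit interval}

Let $\cL_x=g(x,\cdot)\cdot\nabla_y+\frac12{\rm Trace}[hh^\top(x,\cdot)\nabla_y^2]$ be the generator of the frozen SDE. It is elliptic on a compact manifold and depends smoothly on $x$. Hence $\bar f$ is smooth, and $\cL_x\chi(x,\cdot)=f(x,\cdot)-\bar f(x)$ has a solution $\chi$ which is smooth in $(x,y)$.

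Fix a deterministic geometric rough path $\Xi$ with $\|\Xi\|_{[0,1]}\le R$ as the slow driver. Write $\Theta_t=\Theta_{0,t}$ and $\tilde X_t=\Theta_t^{-1}(X_t)$. The slow equation is equivalent to
\[
\frac{d}{dt}\tilde X_t=\Psi_tf(X_t,Y_t),\qquad\Psi_t=(\nabla\Theta_t^{-1})(X_t).
\]
Thus $(\tilde X,Y)$ solves an It\^o SDE with bounded Lipschitz coefficients, and has a unique strong solution. Conditioning on $B$, we obtain the well-posedness of \eqref{SF}. By (R3), the $p$-variations of $X$ and $\Psi$ are at most $C_R$, and
\begin{equation}\label{drift}
|X_t-\Theta_{s,t}(X_s)|\le C_R(t-s),\qquad0\le s\le t\le1 .
\end{equation}

\begin{lemma}\label{lem.av}
Let $\bar X$ solve $d\bar X=\bar f(\bar X)dt+\sigma(\bar X)d\Xi$ with $\bar X_0=X_0$. For $R,\delta>0$ there are $c,C>0$ such that, for small $\ve$,
\[
\PP\Bigl(\sup_{[0,1]}|X-\bar X|>\delta\Bigr)\le Ce^{-c/\ve},
\]
uniformly in the starting point and in $\Xi$ with $\|\Xi\|_{[0,1]}\le R$.
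\end{lemma}

\begin{proof}
Transform $\bar X$ in the same way as $X$. By Gronwall's inequality,
\[
\sup_{[0,1]}|X-\bar X|\le C_R\sup_{t\le1}\Bigl|\int_0^t\Psi_s\{f(X_s,Y_s)-\bar f(X_s)\}ds\Bigr| .
\]
Let $s_l=l\ve$, and let $o_l$ be the oscillation of $(X,\Psi)$ on $[s_l,s_{l+1}]\cap[0,1]$. By H\"older's inequality, $\ve\sum_lo_l\le C_R\ve^{1/p}$. On the $l$-th block we have
\[
\Psi_s\{f(X_s,Y_s)-\bar f(X_s)\}=\Psi_{s_l}\bigl(\cL_{X_s}\chi(X_{s_l},\cdot)\bigr)(Y_s)+O(o_l).
\]
Apply It\^o's formula to $\ve\Psi_{s_l}\chi(X_{s_l},Y_s)$ on each block and add up. The boundary terms telescope up to $O(\ve+\ve\sum_lo_l)$. So the integral equals $O(\ve^{1/p})$ plus a continuous martingale whose quadratic variation is at most $C_R\ve$. The exponential martingale inequality completes the proof.
\end{proof}

\end{document}
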